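# Separating Polynomial-Time Completeness from Constant-Depth Completeness with Modular Gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three unconditional results about reductions computed by constant-depth circuits.

1. There is a set, polynomial-time isomorphic to SAT, that is not NP-complete under $\mathrm{AC}^0[p]$ reductions for any prime $p$. This holds even for nonuniform Turing reductions. Constant-depth circuits with $\mathrm{MOD}_p$ gates and oracle gates for this set need size $2^{m^{\Omega(1)}}$ to compute the majority of $m$ bits.
2. For distinct primes $p$ and $q$, some set is NP-complete under $\mathrm{AC}^0[q]$ many-one reductions but not under $\mathrm{AC}^0[p]$ Turing reductions.
3. Every language can be encoded in polynomial time so that $\mathrm{AC}^0[p]$ circuits with oracle gates for the encoded language are approximated by polynomials of polylogarithmic degree.

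The closest earlier result, the Stop Gap Theorem of Agrawal, Allender, Impagliazzo, Pitassi and Rudich, rules out many-one reductions without modular gates.

## 1 Introduction

The definition of NP-completeness allows a reduction to run for polynomial time, but the familiar reductions need far less. Satisfiability, clique and the other standard complete problems remain complete under reductions computed by constant-depth circuits. Such weak reductions are useful because we can prove lower bounds against them, and so can answer structural questions that are out of reach for polynomial time. This paper asks how many of the NP-complete sets they account for.

### 1.1 Constant-Depth Reductions

Berman and Hartmanis [BH77] conjectured that all NP-complete sets are polynomial-time isomorphic. Agrawal, Allender and Rudich [AAR98] proved the analogous statement for $\mathrm{AC}^0$ reductions, and Agrawal [Agr11] made it uniform. The Gap Theorem of [AAR98] shows that sets complete under $\mathrm{AC}^0$ reductions are already complete under $\mathrm{NC}^0$ reductions. That paper asked whether the collapse extends all the way to polynomial time.

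Agrawal, Allender, Impagliazzo, Pitassi and Rudich [AAI+01] showed that it does not. Their Stop Gap Theorem applies an error-correcting code to SAT and obtains a set that is not complete under $\mathrm{AC}^0$ many-one reductions. That set is complete under $\mathrm{AC}^0[2]$ reductions, however. To our knowledge, it has since remained open whether *every* NP-complete set is complete under $\mathrm{AC}^0[2]$ reductions. See [Agr09, All14] for surveys of this line of work.

We show that the answer is no. One encoding of SAT defeats $\mathrm{AC}^0[p]$ for all primes $p$, even when the reduction is a nonuniform circuit with many layers of oracle gates. Extending the result to the modulus 6 would prove $\mathrm{NP}\not\subseteq\mathrm{AC}^0[6]$. We do not address whether the sets complete under $\mathrm{AC}^0[2]$ reductions are all isomorphic.

### 1.2 Producing Codewords with Polynomials

As in [AAI+01], our set consists of codewords. It is not enough for the encoder to be hard to compute, because a reduction may produce codewords in some other way. What is needed is a lower bound for sampling.

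Such bounds are known for $\mathrm{AC}^0$ [LV12, BIL12] and for polynomials of very small degree [BKMO26, KS26, Zho26]. Byramji, Kane, Morris and Ostuni [BKMO26] record the case of $\mathrm{AC}^0[p]$ as open, so we prove the bound that we need. We borrow the separation of heavy and light outputs from [CGZ22, BKMO26], and the use of a random affine restriction from [CGG24].

Following Smolensky [Smo93], we filter a space of functions by degree. Filtrations also appear in Li's work [Li26] on the correlation bounds of Chattopadhyay et al. [CHL+26]. We regard the filtration as a point of a Euclidean building. If the coordinates of a linear code are computed by low-degree polynomials, then the corresponding characters move this point only slightly. We construct a code for which this forces the point to be near a fixed point of all characters. A dimension count shows that it is not.

The code is built by repeatedly adding vectors along walks in an expander, in the style of derandomized squaring [RV05]. Its analysis uses iterated barycenters, as in the nonlinear spectral calculus of Mendel and Naor [MN13, MN15]. It also needs a Poincaré inequality whose constant does not depend on the building. We know of no published statement of that inequality, and derive it from Corlette's Bochner formula [Cor92] and the regularity theory of Gromov and Schoen [GS92]. Obtaining spectral gaps from Bochner formulas is an established idea; see [Pan98].

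## 2 Preliminaries

Logarithms are to base 2. Circuits have constants, NOT gates, and unbounded fan-in AND, OR and $\mathrm{MOD}_p$ gates. For a language $A$, an *$A$-gate* outputs 1 exactly when its input string is in $A$. The size of a circuit counts its inputs, gates and wires. An *$\mathrm{AC}^0[p]$ Turing reduction* to $A$ is a family of such circuits, with $A$-gates, of constant depth and polynomial size. No uniformity is assumed. Many-one reductions are a special case.

Let $\mathrm{Maj}_\ell^{\oplus k}$ be the XOR of $k$ majorities on disjoint blocks of $\ell$ bits. The case $k=1$ of the next theorem goes back, up to the constant, to Razborov and Smolensky [Raz87, Smo87, Smo93].

**Theorem 2.1** ([CHL+26]). *Let $\ell$ be odd. Over any field, a polynomial of degree at most $d$ agrees with $\mathrm{Maj}_\ell^{\oplus k}$ on at most a $\frac12+\frac12(4d/\sqrt\ell)^k$ fraction of Boolean inputs.*

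A locally finite Euclidean building is a complete CAT(0) space [BH99]. We write $\rho$ for its metric. Balls are convex, and $y\mapsto\rho(y,ay)$ is convex for every isometry $a$.

For a finitely supported random point $Y$, the *barycenter* $b(Y)$ is the unique minimizer of $z\mapsto\mathbb E\,\rho(z,Y)^2$. The minimum value is $\operatorname{Var}(Y)$.

**Theorem 2.2** (see [Stu03]). *In a complete CAT(0) space, $b(Y)$ lies in every closed convex set containing the support of $Y$. For jointly distributed $Y$ and $Y'$, we have $\rho(b(Y),b(Y'))\le\mathbb E\,\rho(Y,Y')$. For every point $z$,*
$$\mathbb E\,\rho(z,Y)^2\ \ge\ \rho(z,b(Y))^2+\operatorname{Var}(Y).\tag{1}$$

**Definition 2.3.** Let $V$ be an $r$-dimensional vector space over a finite field $\mathbb F$. A *filtration* is a function $x:V\to\mathbb R\cup\{-\infty\}$ of the form
$$x\Big(\sum_i c_ie_i\Big)=\max\{x_i: c_i\ne0\},$$
where $e_1,\dots,e_r$ is a basis and the $x_i$ are real. Such a basis is *adapted* to $x$. We write $X(V)$ for the set of filtrations with $\sum_i x_i=0$.

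Any two filtrations $x,y$ have a common adapted basis, because any two flags do. Using such a basis, put
$$\rho(x,y)^2=\frac1r\sum_i\big(x(e_i)-y(e_i)\big)^2.$$

**Theorem 2.4** ([GI63, BT84]). *The function $\rho$ is a well-defined metric. Up to scaling, $X(V)$ is a closed convex subset of a locally finite Euclidean building.*

The building is that of $\mathrm{SL}_r(\mathbb F((\tau)))$, described as a space of norms. A filtration $x$ corresponds to the norm whose logarithm at $\sum_j v_j\tau^j$ is $\max_j(x(v_j)-j)$.

The *energy* of a map $u$ from a Riemannian manifold to a building is $\mathcal E(u)=\int|\nabla u|^2$.

**Theorem 2.5** ([GS92], Lemma 1.1 and Theorems 2.4 and 6.4). *Let $\Omega$ be a compact connected Riemannian manifold with smooth nonempty boundary. Given a Lipschitz map from $\Omega$ to a locally finite Euclidean building, there is a $W^{1,2}$ map $u$ of least energy with the same boundary values. In the interior of $\Omega$ the following hold.*

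- *The map $u$ is locally Lipschitz.*
- *Outside a closed null set $\Sigma$, the map $u$ locally takes values in a Euclidean flat, and its coordinates are harmonic functions.*
- *For every compact subdomain $\Omega_1$ there are Lipschitz functions $\psi_j$ with values in $[0,1]$ that vanish near $\Sigma\cap\Omega_1$, tend to 1 on $\Omega_1\setminus\Sigma$, and satisfy $\int_{\Omega_1}|\nabla^2u|\,|\nabla\psi_j|\to0$.*

## 3 Separation of Completeness Notions

In this section we define the encoding and prove the main results. The encoding comes from the following lemma, which is proved in Section 4.

**Lemma 3.1.** *For every prime $q$ there are an integer $c$ and a polynomial-time algorithm that, given $1^n$ with $n\ge1$, lists $(n+1)^c$ vectors of $\mathbb F_q^n$, starting with the standard basis. This list $T_{q,n}$ has the following property.*

*Suppose that the additive group $\mathbb F_q^n$ acts by isometries on a closed convex subset $X$ of a locally finite Euclidean building. If $x\in X$ and $\rho(x,ax)\le D$ for all $a\in T_{q,n}$, then the whole group fixes a point within distance $cD\log(n+1)$ of $x$.*

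Let $Q$ be a finite nonempty set of primes. For $v\in\{0,1\}^n$, the string $\mathrm{Enc}_Q(v)$ has one bit for each $q\in Q$, each entry $a$ of $T_{q,n}$, and each $j\in\mathbb F_q$. That bit is 1 exactly when $\langle a,v\rangle=j$ in $\mathbb F_q$. The empty string is encoded as $0$.

The map $\mathrm{Enc}_Q$ is one-to-one and length-increasing, and it can be computed and inverted in polynomial time. The length of a codeword determines $n$.

**Theorem 3.2.** *Let $p$ be a prime with $Q\ne\{p\}$. There is a constant $c$ such that the following holds for every language $L$ and every $0<\varepsilon<1/2$. Any circuit of size $S$ and depth $h$ with $\mathrm{MOD}_p$ gates and $\mathrm{Enc}_Q(L)$-gates agrees, on at least a $1-\varepsilon$ fraction of its inputs, with a polynomial over $\mathbb F_p$ of degree at most*
$$\big(c\log(S/\varepsilon)\big)^{40^h}.$$

**Theorem 3.3.** *The set $A=\mathrm{Enc}_Q(\mathrm{SAT})$ is polynomial-time isomorphic to SAT. It is NP-complete under $\mathrm{AC}^0[\prod_{q\in Q}q]$ many-one reductions.*

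*For every prime $p$ with $Q\neq\{p\}$, constant-depth circuits with $\mathrm{MOD}_p$ gates and $A$-gates need size $2^{m^{\Omega(1)}}$ to compute the majority of $m$ bits. In particular, $A$ is not NP-complete under $\mathrm{AC}^0[p]$ Turing reductions.*

Taking $Q=\{2,3\}$ gives one set that works for all primes. Taking $Q=\{q\}$ separates the moduli $q$ and $p$.

*Proof of Theorem 3.3.* To verify membership in $A$, decode the input, check that it is a codeword, and guess a satisfying assignment. Thus $A\in\mathrm{NP}$. SAT reduces to $A$ by a one-to-one, length-increasing, polynomial-time invertible map, so the two sets are isomorphic by [BH77].

Each bit of the encoding tests a sum of input bits, with multiplicities, modulo a prime in $Q$. Since SAT is complete under $\mathrm{AC}^0$ reductions, the completeness claim follows.

For the lower bound we may assume that $m$ is odd. Apply Theorem 3.2 with $\varepsilon=1/4$ and Theorem 2.1 with $k=1$. A circuit for majority must satisfy $(c\log 4S)^{40^h}\ge\sqrt m/8$. ∎

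The same argument with $k=\ell$ gives an average-case bound. For each depth there is a $\delta>0$ such that circuits of size $2^{\ell^\delta}$ with $A$-gates compute $\mathrm{Maj}_\ell^{\oplus\ell}$ on at most a $\frac12+2^{-\ell^\delta}$ fraction of inputs, for all large odd $\ell$.

### 3.1 Approximating the Oracle Gates

Theorem 3.2 rests on the fact that a low-degree polynomial map outputs only a few different codewords, apart from an event of very small probability.

**Lemma 3.4.** *Let $p$ be a prime with $Q\ne\{p\}$. There is a constant $c$ such that the following holds for all $n,d,s\ge1$. Let $P:\mathbb F_p^r\to\mathbb F_p^N$ have coordinates of degree at most $d$, where $N$ is the length of the codewords of $n$-bit strings. Put*
$$w(v)=\Pr_z[P(z)=\mathrm{Enc}_Q(v)],\qquad k=\big\lceil(c\,d\,s\log(n+1))^{12}\big\rceil.$$
*Call $v$ light if $w(v)\le2^{-k-1}$. Then $\sum_{v\text{ light}}w(v)\le2^{-s}$.*

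We first derive the theorem from this lemma.

*Proof of Theorem 3.2.* Let the circuit have inputs $y_1,\dots,y_m$, and put $s=\lceil\log(4S/\varepsilon)\rceil$. Fix a function $\beta:\mathbb F_p^s\to\{0,1\}$ that equals 1 at $\lfloor p^s/2\rfloor$ points. It has degree at most $(p-1)s$. We feed the circuit the bits $y_j=\beta(z_j)$, where $z=(z_1,\dots,z_m)$ is uniform.

Put $d_i=(c's)^{40^i}$ for a large constant $c'$. We assign to each gate at depth $i$ a polynomial in $z$ of degree at most $d_i$. Say that a gate *errs* at $z$ if the polynomials of its inputs are Boolean at $z$, but its own polynomial differs from the gate applied to those values. Each gate will err with probability at most $2\cdot2^{-s}$.

Let the input polynomials $P=(P_1,\dots,P_N)$ of a gate have degree at most $d=d_i$. NOT and $\mathrm{MOD}_p$ gates are represented exactly in degree at most $(p-1)d$. Razborov's approximation represents AND and OR in degree $(p-1)sd$ with error $2^{-s}$. An oracle gate is constant or affine unless $N$ is the codeword length for some $n\ge1$.

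In the remaining case, apply Lemma 3.4. Let $H$ be the set of $v\in L\cap\{0,1\}^n$ that are not light, so $|H|\le2^{k+1}$. Choose independent uniform vectors $r_1,\dots,r_{k+1+s}\in\mathbb F_p^N$, and consider
$$\sum_{v\in H}\ \prod_{j=1}^{k+1+s}\Big(1-\big\langle r_j,\,P(z)-\mathrm{Enc}_Q(v)\big\rangle^{p-1}\Big).$$
For fixed $z$, the term for $v$ equals 1 if $P(z)=\mathrm{Enc}_Q(v)$. Otherwise it is nonzero with probability $p^{-(k+1+s)}$.

Hence, for some choice of the $r_j$, this polynomial is the indicator of $P(z)\in\mathrm{Enc}_Q(H)$ on all but a $2^{-s}$ fraction of the points $z$. The light strings add at most $2^{-s}$ to the error. Since $\log(n+1)\le s\le d$, the degree is at most
$$(p-1)(k+1+s)d=O(d^{37}).$$
This is at most $d_{i+1}$ when $c'$ is large.

The polynomial of the output gate is therefore correct with probability at least $1-2S2^{-s}$. To return to Boolean variables, choose uniform $z_j^0\in\beta^{-1}(0)$ and $z_j^1\in\beta^{-1}(1)$ independently, and substitute
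$$z_j=z_j^0+y_j(z_j^1-z_j^0).$$
If the $y_j$ are independent with $\Pr[y_j=1]=\Pr[\beta=1]$, then $z$ is uniform. This distribution of $y$ is within statistical distance $m2^{-s}$ of uniform. Fixing the best substitution gives a polynomial in $y$ of degree at most $d_h$ and error at most $3S2^{-s}\le\varepsilon$. ∎

### 3.2 Low-Degree Maps Output Few Codewords

Let $E\subseteq\{0,1\}^k$, and let $\mathbb F$ be a finite field. We compare two kinds of filtration on the space $\mathbb F^E$.

- The *degree filtration* assigns to $f$ the least degree $\deg f$ of a polynomial that agrees with $f$ on $E$.
- A *point filtration* has the form $x_\varphi(f)=\max\{\varphi(t):f(t)\ne0\}$ for some $\varphi:E\to\mathbb R$.

**Lemma 3.5.** *If $k$ is sufficiently large and $|E|\ge2^{k-k^{0.1}}$, then $\rho(\deg,x_\varphi)\ge k^{0.09}$ for every $\varphi$.*

*Proof of Lemma 3.4.* Suppose that the light strings have total weight greater than $2^{-s}$. Choose independent uniform $z_0,\dots,z_k\in\mathbb F_p^r$, and put $z(t)=z_0+\sum_it_iz_i$ for $t\in\{0,1\}^k$. These points are uniform and pairwise independent.

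Let $E$ consist of those $t$ for which $P(z(t))$ encodes a light string $v(t)$ and no other $t'$ gives the same codeword. Given that $t$ produces a particular light string, another $t'$ produces it with probability at most $2^k2^{-k-1}=1/2$. We can therefore fix the $z_i$ so that $|E|\ge2^{k-s-1}$. The map $t\mapsto v(t)$ is injective on $E$.

Pick $q\in Q\setminus\{p\}$. Let $\mathbb F$ be a finite extension of $\mathbb F_p$ containing a primitive $q$th root of unity $\zeta$. For $a\in\mathbb F_q^n$ define $\chi_a\in\mathbb F^E$ by
$$\chi_a(t)=\zeta^{\langle a,v(t)\rangle}.$$
The group $\mathbb F_q^n$ acts isometrically on $X(\mathbb F^E)$ by $(ay)(f)=y(\chi_{-a}f)$. Let $x=\deg-\mu$, where the constant $\mu$ is chosen so that $x\in X(\mathbb F^E)$.

If $a\in T_{q,n}$, then $\chi_a$ and $\chi_{-a}$ are linear combinations of $q$ bits of the codeword $P(z(t))$. Both therefore have degree at most $d$. It follows that $|\deg(\chi_{-a}f)-\deg f|\le d$ for all $f\ne0$, and so $\rho(x,ax)\le d$. By Lemma 3.1, the group fixes a filtration $y$ with
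$$\rho(x,y)=O(d\log(n+1)).$$

Each subspace $\{f:y(f)\le j\}$ is closed under multiplication by every $\chi_a$. By injectivity, the indicator function of a point $t\in E$ is
$$q^{-n}\sum_a\zeta^{-\langle a,v(t)\rangle}\chi_a.$$
Each of these subspaces is thus spanned by indicators of points. Hence $y+\mu$ is a point filtration at distance $O(d\log(n+1))$ from $\deg$.

If the constant in the definition of $k$ is large enough, then $k^{0.1}\ge s+1$ and $k^{0.09}$ exceeds this distance. This contradicts Lemma 3.5. ∎

*Proof of Lemma 3.5.* Suppose that the distance is less than $k^{0.09}$. Let $(e_i)$ be a basis adapted to both filtrations, and put $\ell=\lfloor k^{0.4}\rfloor$. Call $i$ *bad* if $|\deg e_i-x_\varphi(e_i)|\ge\ell$. At most $\theta|E|$ indices are bad, where $\theta=k^{0.18}/\ell^2$.

Put $\alpha=\ell/(2k)$, and note that $\theta=o(\alpha)$. Degrees lie in $\{0,\dots,k\}$. So for some integer $u$, at least $\alpha|E|$ indices satisfy $u\le\deg e_i<u+\ell$.

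Let $E'=\{t\in E:\varphi(t)>u-\ell\}$. Write $H(j)$ for the dimension of the space of functions on $E'$ of degree at most $j$. The kernel of restriction to $E'$ is spanned by the $e_i$ with $x_\varphi(e_i)\le u-\ell$. Therefore
$$H(j)=\big|\{i:\deg e_i\le j,\ x_\varphi(e_i)>u-\ell\}\big|.$$
Every index counted by $H(u-2\ell)$ is bad. Every index with $u\le\deg e_i<u+\ell$ that is not bad is counted by $H(u+\ell)$. Thus
$$H(u-2\ell)\le\theta|E|,\qquad H(u+\ell)\ge(\alpha-\theta)|E|.\tag{2}$$

We show that $H$ cannot grow this quickly. Order the multilinear monomials by degree and then lexicographically. Call a monomial *standard* if, on $E'$, it is not a linear combination of smaller ones. Let $n_j$ be the number of standard monomials of degree $j$, so that $H(j)=\sum_{i\le j}n_i$.

Multiplying a nonstandard monomial by a new variable gives a nonstandard monomial. The standard monomials are therefore closed under taking divisors. Counting pairs consisting of a standard monomial and a divisor of degree one less gives
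$$i\,n_i\le(k-i+1)\,n_{i-1}.\tag{3}$$

By (2), some $j$ with $u-2\ell<j\le u+\ell$ has
$$n_j\ge\frac{\alpha|E|}{4\ell}=\frac{|E|}{8k}.$$
Since $n_j\le\binom kj$, Hoeffding's inequality gives $|j-k/2|\le k^{0.56}$. For $j-4\ell<i\le j$, inequality (3) now gives $n_{i-1}\ge(1-O(k^{-0.44}))\,n_i$. As $\ell k^{-0.44}=o(1)$, we have $n_i\ge n_j/2$ throughout this range.

The $\ell$ values $i$ with $j-4\ell<i\le j-3\ell$ are all at most $u-2\ell$. Hence $H(u-2\ell)\ge\alpha|E|/8$, which contradicts (2). ∎

## 4 Construction of the Code

This section proves Lemma 3.1. We need a family of graphs that expand with respect to every building.

**Lemma 4.1.** *There are an infinite group $\Lambda\le\mathrm{GL}_{24}(\mathbb Z)$, a finite symmetric generating set $U$ containing the identity, and a constant $0<\gamma<1$ with the following property. Let $G_i$ be the image of $\Lambda$ modulo $2^i$. For every $i$ and every map $F$ from $G_i$ to a locally finite Euclidean building,*
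$$\mathbb E_{g\in G_i}\operatorname{Var}_{u\in U}F(gu)\ \ge\ \gamma\operatorname{Var}_{g\in G_i}F(g).\tag{4}$$

### 4.1 From Expanders to Fixed Points

*Proof of Lemma 3.1.* The ratios $|G_{i+1}|/|G_i|$ are at most $2^{24^2}$. Words of length $j$ in $U$ have entries of size $2^{O(j)}$, so $|G_i|=\Omega(i)$. Given $\ell$, we can therefore construct the first $G_i$ of size at least $\ell$ in time polynomial in $\ell$. Its size is $O(\ell)$.

Fix integers $t$ and $R$ such that
$$(1-\gamma)^{t/2}\le\gamma/4,\qquad(1-1/R)(1+\gamma/2)\ge1+\gamma/4.$$

Given a list $\alpha$ of $\ell$ vectors, define a new list $\alpha^+$ as follows. Let $G$ be the first $G_i$ of size at least $R\ell$. Label its elements cyclically with the entries of $\alpha$, and write $a_g$ for the label of $g$. Then
$$\alpha^+=\big(a_g+a_{gu_1\cdots u_t}\ :\ g\in G,\ u_1,\dots,u_t\in U\big).$$
This list has length $O(\ell)$.

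Let $\alpha_0$ consist of the $n$ standard basis vectors followed by $0$, and let $\alpha_{j+1}=\alpha_j^+$. Let $J$ be least with
$$(1+\gamma/4)^J\ge4q^2n^2(n+1).$$
The list $T_{q,n}$ is the concatenation of $\alpha_0,\dots,\alpha_J$, padded with zeros. Since $J=O(\log(n+1))$, it has polynomial length and is computable in polynomial time.

Now consider an action and a point $x$ as in the lemma. The set
$$K=\{y\in X:\rho(y,ay)\le D\text{ for all }a\in T_{q,n}\}$$
is closed and convex, and it contains $x$. It is invariant because the group is abelian. For a list $\alpha$, let $V_\alpha(y)$ be the variance of $ay$ when $a$ is a uniform entry of $\alpha$.

**Claim.** *For $j<J$ and $y\in K$, there is a $y'\in K$ with $\rho(y,y')\le D$ and*
$$V_{\alpha_{j+1}}(y)\ge(1+\gamma/4)\min\{V_{\alpha_j}(y),V_{\alpha_j}(y')\}.$$

To prove the claim, take the group $G$ and the labels $a_g$ used to form $\alpha_j^+$. Put $F_0(g)=a_gy$. Let $F_{i+1}(g)$ be the barycenter of $F_i(gu)$ for uniform $u\in U$, and let $y'$ be the barycenter of $F_t(g)$ for uniform $g$. All these points lie in $K$ and in the ball of radius $D$ about $y$.

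Apply (1) with $z$ the barycenter of $F_i$, average over $g$, and use (4). This gives
$$\operatorname{Var}F_i\ge\operatorname{Var}F_{i+1}+\gamma\operatorname{Var}F_i.$$
Write $B=\operatorname{Var}_g(a_gy)$ and $B'=\operatorname{Var}_g(a_gy')$. By the choice of $t$,
$$\mathbb E_g\,\rho(F_t(g),y')^2\le(\gamma/4)^2B.\tag{5}$$

Let $z\in X$ be arbitrary, and put $z_g=(-a_g)z$. Apply (1) successively to the averages over $u_t,u_{t-1},\dots,u_1$. Keep the variance term from the first application and bound it by (4). We obtain
$$\mathbb E\,\rho\big(z,(a_g+a_{gu_1\cdots u_t})y\big)^2=\mathbb E\,\rho\big(z_g,F_0(gu_1\cdots u_t)\big)^2\ \ge\ \mathbb E_g\,\rho(z_g,F_t(g))^2+\gamma B.$$

Let $\mu=\min\{B,B'\}$. We have $\mathbb E_g\,\rho(z_g,y')^2=\mathbb E_g\,\rho(z,a_gy')^2\ge\mu$. By (5) and the triangle inequality in $L^2$,
$$\mathbb E_g\,\rho(z_g,F_t(g))^2\ \ge\ \mu-\tfrac\gamma2\sqrt{\mu B}\ \ge\ \mu-\tfrac\gamma2B.$$
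Minimizing over $z$ gives $V_{\alpha_{j+1}}(y)\ge(1+\gamma/2)\mu$.

Each entry of $\alpha_j$ labels at least $(1-1/R)|G|/|\alpha_j|$ elements of $G$. Hence $B\ge(1-1/R)V_{\alpha_j}(y)$ and $B'\ge(1-1/R)V_{\alpha_j}(y')$. The claim follows from the choice of $R$.

Start from $V_{\alpha_J}(x)\le D^2$ and apply the claim for $j=J-1,\dots,0$. At each step keep whichever of $y,y'$ has the smaller variance. We reach a point $y$ with
$$\rho(x,y)\le JD,\qquad V_{\alpha_0}(y)\le\frac{D^2}{4q^2n^2(n+1)}.$$

The $n+1$ points $ay$ with $a\in\alpha_0$ are then within $D/(2qn)$ of their barycenter. So each basis vector moves $y$ by at most $D/(qn)$, and every group element moves $y$ by at most $D$. The barycenter of the orbit of $y$ is a fixed point within distance $(J+1)D$ of $x$. ∎

### 4.2 The Poincaré Inequality

Let $\mathbf H$ be the quaternionic hyperbolic plane, the 8-dimensional symmetric space of $\mathrm{Sp}(2,1)$. We use two standard facts about it.

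- Its Ricci curvature is a negative constant $-\kappa$.
- It carries an invariant parallel 4-form $\omega$, whose stabilizer in $\mathrm{GL}_8(\mathbb R)$ is $\mathrm{Sp}(2)\mathrm{Sp}(1)\subset\mathrm{SO}(8)$ [Sal89, Cor92].

Let $\Lambda$ be the group of $3\times3$ quaternionic matrices with coefficients in $\mathbb Z[\sqrt2]$ that preserve $|x_1|^2+|x_2|^2-\sqrt2\,|x_3|^2$ and are congruent to the identity modulo 3. The Galois conjugate of this form is definite, so $\Lambda$ is a cocompact lattice in $\mathrm{Sp}(2,1)$; see [Bor63]. It acts faithfully on $\mathbb Z^{24}$, and the congruence condition makes it torsion-free.

Let $\Lambda_i$ be the kernel of $\Lambda\to G_i$, and let $M=\Lambda_i\backslash\mathbf H$. This is a closed connected manifold. Unless stated otherwise, constants below depend neither on $i$ nor on the building.

We begin with a form of Corlette's Bochner formula on $M\times\mathbb R$. We write $\nabla_M$ for the gradient in the directions of $M$.

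**Lemma 4.2.** *There is a constant $C$ with the following property. To each harmonic function $f$ on an open subset of $M\times\mathbb R$ one can assign a vector field $Z_f$, given by a fixed bilinear expression in $\nabla^2f$ and $\nabla f$, such that*
$$\operatorname{div}Z_f\ge|\nabla^2f|^2+|\nabla_Mf|^2,\qquad|Z_f|\le C|\nabla^2f|\,|\nabla f|.$$

*Proof.* Since $\omega$ is parallel and $f$ is harmonic, the Weitzenböck formula shows that the Hodge Laplacian annihilates $f\omega$. It therefore annihilates the closed form $\beta=df\wedge\omega$. Hence $\sigma=d^*\beta$ satisfies $d\sigma=0$. In an orthonormal frame $(e_a)$ with dual frame $(e^a)$,
$$\sigma=\sum_{a,b}(\nabla^2f)_{ab}\;e^b\wedge\iota_{e_a}\omega.$$

The right side is an injective linear function of the symmetric traceless matrix $\nabla^2f$. To see this, suppose that it vanishes.

- The terms without $dt$ say that the $M\times M$ block lies in the Lie algebra of the stabilizer of $\omega$. That block is then both symmetric and skew-symmetric, so it is zero.
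- The terms with $dt$ give $\iota_w\omega=0$, where $w$ is the mixed block. Since $\mathrm{Sp}(2)$ is transitive on directions and $\omega\ne0$, we get $w=0$.
- The remaining entry is zero because the trace is zero.

By homogeneity, $|\sigma|^2\ge c_0|\nabla^2f|^2$ for a constant $c_0>0$.

Put $Y=\sum_a\langle e^a\wedge\sigma,\beta\rangle e_a$. Then
$$\operatorname{div}Y=\langle d\sigma,\beta\rangle-\langle\sigma,d^*\beta\rangle=-|\sigma|^2.$$
The classical Bochner formula gives
$$\operatorname{div}\big(\nabla^2f(\nabla f)\big)=|\nabla^2f|^2-\kappa|\nabla_Mf|^2.$$
So we may take $Z_f=-c_0^{-1}(1+\kappa^{-1})\,Y-\kappa^{-1}\nabla^2f(\nabla f)$. ∎

**Lemma 4.3.** *There is a constant $T$ such that every Lipschitz map $f$ from $M$ to a locally finite Euclidean building satisfies*
$$\inf_z\int_M\rho(f,z)^2\le4T^2\,\mathcal E(f).$$

*Proof.* Let $u$ be a map of least energy on $M\times[0,T]$ that equals $f$ on both ends. Comparison with the map that is constant in $t$ gives $\mathcal E(u)\le T\mathcal E(f)$.

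Outside the set $\Sigma$ of Theorem 2.5, let $Z$ be the sum of the fields $Z_{u^a}$ over local Euclidean coordinates $u^a$ of $u$. Two choices of coordinates differ by a Euclidean isometry. This leaves the sum unchanged, so $Z$ is well defined. By Lemma 4.2 and the Cauchy–Schwarz inequality,
$$\operatorname{div}Z\ge|\nabla^2u|^2+|\nabla_Mu|^2,\qquad|Z|\le C|\nabla^2u|\,|\nabla u|.$$

Let $\eta(t)$ equal 1 on $[2T/5,3T/5]$, vanish outside $[T/5,4T/5]$, and be linear in between. Take the functions $\psi_j$ of Theorem 2.5 for $\Omega_1=M\times[T/5,4T/5]$. The field $\eta^2\psi_jZ$ has compact support away from $\Sigma$, so its divergence integrates to zero. Thus
$$\int\eta^2\psi_j\big(|\nabla^2u|^2+|\nabla_Mu|^2\big)\le2C\int\psi_j\,\eta\,|\eta'|\,|\nabla^2u|\,|\nabla u|+C\int\eta^2|\nabla\psi_j|\,|\nabla^2u|\,|\nabla u|.$$

The first term on the right is at most $\int\eta^2\psi_j|\nabla^2u|^2+C^2\int|\eta'|^2|\nabla u|^2$. The second tends to zero, because $|\nabla u|$ is bounded on $\Omega_1$. Cancel the Hessian terms, which are finite, and let $j\to\infty$. We get
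$$\int\eta^2|\nabla_Mu|^2\le\frac{25C^2}{T^2}\,\mathcal E(u)\le\frac{25C^2}{T}\,\mathcal E(f).$$

For some $t\in[2T/5,3T/5]$, the Lipschitz map $f_1=u(\cdot,t)$ therefore has energy at most $125C^2\mathcal E(f)/T^2$. Fix $T$ so that this is at most $\mathcal E(f)/4$. Integrating along the $t$ direction also gives
$$\int_M\rho(f,f_1)^2\le T\,\mathcal E(u)\le T^2\mathcal E(f).$$

Repeating the construction produces maps $f_j$ with $\mathcal E(f_j)\le4^{-j}\mathcal E(f)$. All of them are within $L^2$ distance $2T\sqrt{\mathcal E(f)}$ of $f$.

Finally, $\inf_z\int_M\rho(f_j,z)^2\le C_M\,\mathcal E(f_j)$ by the ordinary Poincaré inequality, obtained by integrating along paths in $M$. The constant $C_M$ depends on $M$, but the right side still tends to zero as $j\to\infty$. The lemma follows. ∎

*Proof of Lemma 4.1.* Choose a smooth, compactly supported $\theta\ge0$ on $\mathbf H$ with $\sum_{\lambda\in\Lambda}\theta(\lambda^{-1}\xi)=1$ for all $\xi$. Let $U$ be the set of $\lambda$ for which $\lambda\operatorname{supp}\theta$ meets $\operatorname{supp}\theta$. This set is finite and symmetric, and it contains the identity. It generates $\Lambda$ because $\mathbf H$ is connected.

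For $g\in G_i$, let $\theta_g(\xi)$ be the sum of $\theta(\lambda^{-1}\xi)$ over all $\lambda$ that map to $g$. These functions form a partition of unity on $M$. Each has integral $\nu=\int_{\mathbf H}\theta$, and $\sum_g|\nabla\theta_g|$ is bounded independently of $i$. If the supports of $\theta_g$ and $\theta_{g'}$ meet, then $g'\in gU$.

Given $F$, let $f(\xi)$ be the barycenter of the points $F(g)$ with weights $\theta_g(\xi)$. Put
$$\ell(g)=\max_{u\in U}\rho(F(g),F(gu)).$$
By Theorem 2.2, the map $f$ is Lipschitz, and on the support of $\theta_g$ it satisfies $\rho(f,F(g))\le\ell(g)$ and $|\nabla f|=O(\ell(g))$. Hence $\mathcal E(f)=O\big(\sum_g\ell(g)^2\big)$.

For every point $z$,
$$\nu\sum_g\rho(F(g),z)^2\le2\int_M\rho(f,z)^2+2\nu\sum_g\ell(g)^2.$$
Lemma 4.3 now gives $\operatorname{Var}_gF(g)=O(\mathbb E_g\,\ell(g)^2)$. Since $U$ contains the identity, $\ell(g)^2\le2|U|\operatorname{Var}_{u\in U}F(gu)$. This proves (4). ∎
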